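\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{cite}
\usepackage{cleveref}
\usepackage{geometry}

\allowdisplaybreaks
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Self-Similar Gelation for Nearly Multiplicative Kernels]{Self-Similar Gelation for the Coagulation-Fragmentation Equation with Size Diffusion and Nearly Multiplicative Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
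Dynamical scaling at the gel point is proved for homogeneous coagulation kernels close to $xy$, among them $(xy)^\mu$ with $\mu<1$ close to one. A positive and exponentially decaying self-similar profile is shown to attract the solutions issued from a large set of initial values, with or without size diffusion and bounded fragmentation. For a kernel of degree $\lambda$, the exponent of the size distribution at the gel point equals $1+3\lambda/4$ up to second order terms, and not the classical value $(\lambda+3)/2$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%
\section{Introduction}\label{S.1}
%%%%%%%%%%%%%%%%

Consider particles which merge pairwise at rate $k$, break up at rate $a$ with daughter distribution $b$, and whose sizes fluctuate with diffusion coefficient $D\ge 0$. Their size distribution $\phi$ solves
\begin{subequations}\label{FD}
\begin{align}
\partial_t\phi &= D\partial_x^2\phi+\mathcal{F}(\phi)+\mathcal{K}(\phi)\,, \qquad t>0\,,\ x>0\,, \label{FD.1}\\
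D\phi(t,0)&=0\,,\qquad t>0\,, \label{FD.2}\\
\phi(0,x)&=f(x)\,,\qquad x>0\,, \label{FD.3}
\end{align}
\end{subequations}
where
\begin{align*}
\mathcal{F}(\phi)(x)&:=\int_x^\infty a(y)b(x,y)\phi(y)\,\rd y-a(x)\phi(x)\,,\\
\mathcal{K}(\phi)(x)&:=\frac12\int_0^x k(y,x-y)\phi(y)\phi(x-y)\,\rd y-\phi(x)\int_0^\infty k(x,y)\phi(y)\,\rd y\,.
\end{align*}
This model was put forward for the growth of ice crystals \cite{FJMO}. It reduces to Smoluchowski's coagulation equation when $D=0$ and $a=0$. Lauren\c{c}ot \& Walker \cite{LW} prove its local well-posedness for kernels controlled by a power of the fragmentation rate, together with a blow-up alternative and a global existence theorem. The present paper deals with the opposite regime, in which coagulation prevails, and describes the singularity which then forms.

For Smoluchowski's equation with a kernel that is homogeneous of degree $\lambda>1$, mass is typically lost in finite time \cite{EMP}, a phenomenon called gelation. The \emph{dynamical scaling hypothesis} \cite{HEZ, vDE, Ley, BLL} predicts that, as $t$ approaches the gel time $T$,
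\begin{equation}\label{SH}
\phi(t,x)\approx m_*\,\ell(t)^{-\tau}\,\Phi\Big(\frac{x}{\ell(t)}\Big)\,,\qquad \ell(t)\approx \ell_*\,(T-t)^{-1/(\lambda+1-\tau)}\,,
\end{equation}
where neither the profile $\Phi$ nor the exponent $\tau$ depends on the initial value, and that $\phi(T)$ has a tail of order $x^{-\tau}$. Dimensional analysis does not determine $\tau$. The classical theory \cite{HEZ, vDE} gives $\tau=(\lambda+3)/2$, whereas numerical simulations point to smaller values \cite{Lee}, see also \cite{EF}.

For the solvable kernel $k(x,y)=xy$, the validity of \eqref{SH} is established by Menon \& Pego \cite{MP}. Bonacini, Niethammer \& Vel\'azquez \cite{BNV} construct a profile for the diagonal kernel of large homogeneity. Closest to our work, Breschi \& Fontelos \cite{BF} construct self-similar solutions with an anomalous exponent for $k(x,y)=(xy)^{1-\ve}$ and small $\ve$, the positivity of which is only supported by a formal argument, see \cite[Section~1]{BNV}. For these product kernels, which are the standard model of gelation, neither the existence of a non-negative profile nor the convergence of any solution with finite mass seems to be known. We prove both, for a class of kernels which is not tied to any algebraic form.

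\subsection*{Notation and Assumptions}

The fragmentation coefficients $a$ and $b$ are non-negative Borel functions with
\begin{equation}\label{AB}
\|a\|_\infty:=\sup_{x>0}a(x)<\infty\,,\qquad \int_0^y x\,b(x,y)\,\rd x=y\,,\quad y>0\,.
\end{equation}
The coagulation kernel is homogeneous of degree $\lambda\le 2$ and is written as
\begin{subequations}\label{K}
\begin{equation}\label{K1}
k(x,y)=xy\,e^{g(x,y)}\,,\qquad g\in C^4\big((0,\infty)^2\big)\,,\quad g(x,y)=g(y,x)\,,\quad g(1,1)=0\,.
\end{equation}
Its distance to $xy$ is measured by a parameter $\ve>0$ such that
\begin{equation}\label{K2}
\big|(x\partial_x)^j g\big|\le\ve \ \text{ for }\ 1\le j\le 4\,,\qquad k(x,1)\le e^{\ve}x\ \text{ for }\ x\ge 1\,.
\end{equation}
\end{subequations}

All measures are non-negative Radon measures on $(0,\infty)$. For such a measure $u$, we set $\langle u,\vt\rangle:=\int\vt\,\rd u$ and $M_r(u):=\langle u,x^r\rangle$, as well as
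\begin{align*}
\chi_\vt(x,y)&:=\vt(x+y)-\vt(x)-\vt(y)\,,\qquad Q[u](\vt):=\frac12\iint k\,\chi_\vt\,u(\rd x)u(\rd y)\,,\\
\cL\vt(y)&:=D\vt''(y)+a(y)\Big[\int_0^y\vt(x)b(x,y)\,\rd x-\vt(y)\Big]\,.
\end{align*}
A \emph{test function} is a function $\vt\in C^2((0,\infty))$ which vanishes near zero and for which $\vt''$ has compact support.

Let $f$ be a measure with $0<M_1(f)+M_5(f)<\infty$. A \emph{solution} to \eqref{FD} on $[0,T)$ is a vaguely continuous family of measures $\phi(t)$ such that $M_1(\phi(t))=M_1(f)$, $M_5(\phi)$ is locally bounded, and
\begin{equation}\label{W}
\langle\phi(t),\vt\rangle=\langle f,\vt\rangle+\int_0^t\big(Q[\phi(s)](\vt)+\langle\phi(s),\cL\vt\rangle\big)\,\rd s
\end{equation}
for all test functions $\vt$. The boundary condition \eqref{FD.2} is encoded in the conservation of mass. The solution is \emph{maximal} if $T=\infty$ or $M_5(\phi)$ is unbounded. The existence of maximal solutions is recorded in \Cref{P.E}; their uniqueness is not needed.

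The mean size and the coagulation rate of $f$ are
\begin{equation*}
\ell(f):=\frac{M_3(f)}{M_2(f)}\,,\qquad A(f):=M_2(f)\,\ell(f)^{\lambda-2}\,,
\end{equation*}
and its normalization $\mathcal{S}f$ is the measure defined by
\begin{equation*}
\langle\mathcal{S}f,\vt\rangle:=\frac{\ell(f)^2}{M_2(f)}\,\big\langle f,\vt(\cdot/\ell(f))\big\rangle\,.
\end{equation*}
It belongs to
\begin{equation*}
\cU:=\{u\,:\,M_2(u)=M_3(u)=1\,,\ \rho(u)<\infty\}\,,\qquad \rho(u):=M_{5/3}(u)+M_5(u)\,.
\end{equation*}
Finally, the right-hand side of \eqref{SH} solves Smoluchowski's equation for a suitable $\ell_*$ when there is $\beta>0$ such that
\begin{equation}\label{PE}
\beta\,\big\langle\Phi,x\vt'-(\tau-1)\vt\big\rangle=Q[\Phi](\vt)\quad\text{for all test functions }\vt\,.
\end{equation}

\bigskip

We first show that the nonlinear eigenvalue problem \eqref{PE} has a solution.

\begin{theorem}[{\bf Self-Similar Profile}]\label{th1}
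There are absolute constants $\ve_*,c_*\in(0,1)$ with the following property. If $k$ satisfies \eqref{K} with $\ve\le\ve_*$, then \eqref{PE} has exactly one solution $(\Phi,\tau,\beta)\in\cU\times\mathbb{R}\times(0,\infty)$ with $\rho(\Phi)\le e^{c_*/\ve}$.

\medskip
\noindent{\bf (a) Shape:} The measure $\Phi$ has a positive density, $\int_1^\infty e^{cx}\Phi(\rd x)<\infty$ for some $c>0$, and there is $\kappa>0$ such that
\begin{equation}\label{small}
\int_0^x y^2\,\Phi(\rd y)\sim\kappa\,x^{3-\tau}\quad\text{as }x\to0\,.
\end{equation}

\noindent{\bf (b) Anomalous Exponent:} There is an absolute constant $C$ such that
\begin{equation}\label{tau}
\Big|\tau-1-\frac{3\lambda}{4}\Big|\le C\ve^2\,.
\end{equation}
\end{theorem}

Our main result is that this profile governs the formation of the singularity.

\begin{theorem}[{\bf Self-Similar Gelation}]\label{th2}
Assume \eqref{AB} and \eqref{K} with $\ve\le\ve_*$. Let $\phi$ be a maximal solution to \eqref{FD} on $[0,T)$ whose initial value satisfies
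\begin{subequations}\label{I}
\begin{align}
M_1(f)M_5(f)&\le e^{c_*/\ve}\,M_3(f)^2\,,\label{I1}\\
\|a\|_\infty+D\,\frac{M_1(f)^3M_3(f)}{M_2(f)^4}&\le c_*A(f)\,.\label{I2}
\end{align}
\end{subequations}
Then $T<\infty$, and there are $\ell_*>0$ and $m_*>0$ such that the following statements hold as $t\to T$.

\medskip
\noindent{\bf (a) Scaling Laws:} With $\ell(t):=\ell(\phi(t))$,
\begin{align*}
\ell(t)&=\ell_*\,(T-t)^{-1/(\lambda+1-\tau)}\big(1+O((T-t)^{1/6})\big)\,,\\
M_2(\phi(t))&=m_*\,\ell(t)^{3-\tau}\big(1+O((T-t)^{1/6})\big)\,.
\end{align*}

\noindent{\bf (b) Convergence:} $\langle\mathcal{S}\phi(t)-\Phi,\vt\rangle\to0$ for every continuous function $\vt$ with $|\vt|\le x^{5/3}+x^4$. This quantity is $O((T-t)^{1/6})$, uniformly in $\vt$, if also $\vt\in C^4$ and $|\vt^{(4)}|\le x^{-7/3}+1$.

\medskip
\noindent{\bf (c) Distribution at the Gel Point:} $\phi(t)$ converges vaguely to a measure $\phi(T)$, and
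\begin{equation}\label{large}
\int_0^x y^2\,\phi(T,\rd y)\sim m_*\kappa\,x^{3-\tau}\quad\text{as }x\to\infty\,.
\end{equation}
\end{theorem}

For Smoluchowski's equation, we deduce that $T$ is the time at which the loss of mass sets in, and we identify the rate of this loss.

\begin{corollary}[{\bf Loss of Mass}]\label{cor}
In the setting of \Cref{th2}, let $D=0$ and $a=0$. Let $(\phi(t))_{T\le t<T_1}$ be a family of measures with bounded mass which starts from $\phi(T)$ and satisfies the weak formulation \eqref{W} on $[T,T_1)$ for all bounded Lipschitz functions with $\vt(0)=0$. Then there is $C>1$ such that, for $t>T$ close to $T$,
\begin{equation*}
\frac1C\,(t-T)^{\theta}\le M_1(\phi(T))-M_1(\phi(t))\le C\,(t-T)^{\theta}\,,\qquad\theta:=\frac{\tau-2}{\lambda+1-\tau}\,.
\end{equation*}
\end{corollary}

Some comments on the assumptions and on the results are in order.

\medskip
\noindent{\bf (i)} The classical kernels
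\begin{equation*}
k(x,y)=\frac12\big(x^\mu y^\nu+x^\nu y^\mu\big)\,,\qquad \mu\le\nu\le1\,,\quad 0<\mu<1\,,
\end{equation*}
satisfy \eqref{K} with $\ve=1-\mu\le 2-\lambda$. By \eqref{tau},
\begin{equation*}
\frac{\lambda+3}{2}-\tau=\frac{2-\lambda}{4}+O(\ve^2)\,,\qquad\theta=3-\frac4\lambda+O(\ve^2)\,.
\end{equation*}
For $\mu$ close to one, the predictions $\tau=(\lambda+3)/2$ and $\theta=1$ of \cite{HEZ, vDE} are therefore both false. Note that the first order correction in \eqref{tau} depends on the kernel only through $\lambda$.

\medskip
\noindent{\bf (ii)} Condition \eqref{I1} holds for monodisperse initial values, so that the discrete coagulation equation is covered. More generally, it holds for any $f$ supported in an interval $[x_0,x_0e^{c_*/(2\ve)}]$, and for any given $f$ once $\ve$ is small enough.

\medskip
\noindent{\bf (iii)} Condition \eqref{I2} is void for Smoluchowski's equation. For arbitrary $D$ and $a$, it is met after multiplying $f$ by a large constant. Size diffusion and bounded fragmentation then alter neither $\Phi$ nor $\tau$.

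\begin{remark}\label{rem1}
The results are perturbative with respect to the kernel. We do not compute $\ve_*$, and nothing is claimed for $(xy)^\mu$ with $\mu$ close to $1/2$, where another branch of solutions is found numerically in \cite{EF}. Also, \eqref{I1} excludes initial values made of populations with extremely different sizes, and we have not been able to remove it.
\end{remark}

The proof rests on a contraction property of the normalized flow. Contraction in distances based on the Laplace transform is known for the solvable kernels \cite{CLT}, and a perturbation argument yields the scaling hypothesis near the constant kernel \cite{CT}. In our case $k/(xy)$ is in general not bounded and the profile has infinite mass, so that the perturbation has the same order as the coagulation operator itself. We use instead weighted distances of Zolotarev type \cite{Zol}, for which the leading part of the operator has a sign for \emph{every} kernel. The idea of estimating primitives of the difference of two solutions in $L_1$ comes from the uniqueness proof of Fournier \& Lauren\c{c}ot \cite{FL}.

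\Cref{S.2} introduces the scaling variables. The contraction is proved on bounded subsets of $\cU$ in \Cref{S.3}, and an absorbing set is found in \Cref{S.4}. \Cref{S.5} contains the proofs of the main results.

\bigskip

From now on, \eqref{AB} and \eqref{K} hold with $\ve\le1/24$. Unless stated otherwise, $C$ and $C_i$ denote absolute positive constants.

%%%%%%%%%%%%%%%%
\section{Weak Solutions and Scaling Variables}\label{S.2}
%%%%%%%%%%%%%%%%

\subsection{Weak Solutions}

Set $w(x):=\max\{1,x^{-2\ve}\}$. Euler's identity gives $\lambda-2=(x\partial_x+y\partial_y)g\ge-2\ve$, and $k(x,y)=y^\lambda k(x/y,1)\le e^\ve xy^{\lambda-1}$ for $y\le x$. Hence
\begin{equation}\label{kb}
e^{g(x,y)}\le e^\ve\,w(\min\{x,y\})\le e^\ve\,w(x)w(y)\,,\qquad|g(x,y)|\le\ve\big(|\ln x|+|\ln y|\big)\,.
\end{equation}
For $r\in[5/3,5]$, let $\cT_r$ be the set of functions $\vt\in C^1([0,\infty))\cap C^2((0,\infty))$ with $\vt(0)=\vt'(0)=0$ and $|\vt''|\le x^{r-2}$. We denote the linear span of these sets by $\cT$. Since
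\begin{equation}\label{chi}
\chi_\vt(x,y)=\int_0^x\int_0^y\vt''(x_*+y_*)\,\rd y_*\rd x_*\,,
\end{equation}
any $\vt\in\cT_r$ satisfies, by \eqref{AB},
\begin{equation}\label{tb}
|\vt|+|x\vt'|\le3x^r\,,\qquad|\chi_\vt|\le Cxy(x+y)^{r-2}\,,\qquad|\cL\vt|\le Dx^{r-2}+2\|a\|_\infty x^r\,.
\end{equation}
Terms carrying the factor $D$ are understood to vanish when $D=0$.

\begin{lemma}\label{L.1}
A solution $\phi$ to \eqref{FD} satisfies
\begin{equation}\label{neg}
D\int_0^tM_{-1/3}(\phi(s))\,\rd s\le2D^{1/3}M_1(f)\big(1+t+\|a\|_\infty t\big)\,,
\end{equation}
and \eqref{W} holds for all $\vt\in\cT$.
\end{lemma}

\begin{proof}
Let $D>0$, and let $\vt$ be a test function with $0\le\vt''\le x^{-1/3}\mathbf{1}_{(0,\sqrt D)}$. Then $0\le\vt\le\frac32D^{1/3}x$, $\chi_\vt\ge0$, and $\cL\vt\ge D\vt''-\|a\|_\infty\vt$. Thus \eqref{W} gives
\begin{equation*}
D\int_0^t\langle\phi,\vt''\rangle\,\rd s\le\frac32D^{1/3}M_1(f)\big(1+\|a\|_\infty t\big)\,.
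\end{equation*}
Monotone convergence and the bound $Dx^{-1/3}\le D^{1/3}x$ for $x\ge\sqrt D$ lead to \eqref{neg}. The second statement follows by truncating $\vt''$ and using \eqref{kb}, \eqref{tb}, \eqref{neg}, and dominated convergence.
\end{proof}

\begin{proposition}\label{P.E}
Suppose that $a$ is continuous and that $b(x,y)=B(x/y)/y$ for some function $B$. Then \eqref{FD} has a maximal solution for every $f$ with $0<M_1(f)+M_5(f)<\infty$.
\end{proposition}

\begin{proof}
We replace $D$ by $D+1/n$, $k$ by an increasing sequence of continuous symmetric truncations with compact support in $(0,\infty)^2$, and $f$ by mollifications $f_n$ with $M_1(f_n)\to M_1(f)$ and $M_5(f_n)\to M_5(f)$. By \cite[Theorems~1.1 and~1.2]{LW}, applied with $\theta_0=0$, $\theta=1/4$, $m=5$, and $\xi=0$, the resulting problem has a global non-negative mass-conserving strong solution $\phi_n$ in $L_1((0,\infty),(x+x^5)\rd x)$. \Cref{L.1} applies to $\phi_n$ and gives, along with \eqref{kb},
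\begin{equation*}
\frac{\rd}{\rd t}M_5\le C(M_1+M_5)^2+20(D+1)(M_1+M_5)\,.
\end{equation*}
Thus $M_5(\phi_n)$ is bounded on an interval whose length depends only on $D$ and $M_1(f)+M_5(f)$.

For a test function $\vt$, the functions $\vt/(x+x^5)$ and $\cL\vt/(x+x^5)$ belong to $C_0((0,\infty))$, and $k\chi_\vt/[(x+x^5)(y+y^5)]$ belongs to $C_0((0,\infty)^2)$. By the Arzel\`a-Ascoli theorem, a subsequence of $(\phi_n)$ converges vaguely to a family $\phi$ satisfying \eqref{W} and $M_1(\phi(t))\le M_1(f)$. Taking convex test functions which increase to $x$ in \eqref{W} gives the reverse inequality, because the contributions of coagulation and diffusion are non-negative and that of fragmentation tends to zero by \eqref{AB}. Iterating this construction yields a maximal solution.
\end{proof}

\subsection{Scaling Variables}

For $u\in\cU$, both $\hat u:=x^2u$ and $x\hat u$ are probability measures. By Jensen's inequality, $M_r(u)\ge1$ for $r\notin(2,3)$, and in particular $\rho(u)\ge2$. We put
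\begin{equation*}
q_2[u]:=Q[u](x^2)=\iint e^g\,\rd\hat u\,\rd\hat u\,,\qquad q_3[u]:=Q[u](x^3)=3\iint x\,e^g\,\rd\hat u\,\rd\hat u\,,
\end{equation*}
as well as $\alpha[u]:=2q_3[u]-3q_2[u]$, $\beta[u]:=q_3[u]-q_2[u]$, and
\begin{equation*}
\cG[u](\vt):=Q[u](\vt)+\alpha[u]\langle u,\vt\rangle-\beta[u]\langle u,x\vt'\rangle\,,\qquad\vt\in\cT\,.
\end{equation*}
If $\Phi\in\cU$ solves \eqref{PE}, then \eqref{PE} extends to $\vt\in\cT$. The choices $\vt=x^2$ and $\vt=x^3$ then show that \eqref{PE} is equivalent to
\begin{equation}\label{PE2}
\cG[\Phi]=0\,,\qquad\beta=\beta[\Phi]\,,\qquad\tau-1=\frac{\alpha[\Phi]}{\beta[\Phi]}\,.
\end{equation}

We write $\cG_0$ for the operator associated with the kernel $xy$, in which case $\alpha\equiv3$ and $\beta\equiv2$. The classical profile \cite{MP}
\begin{equation*}
\Phi_0(x):=(2\pi)^{-1/2}x^{-5/2}e^{-x/2}
\end{equation*}
belongs to $\cU$ and satisfies $\cG_0[\Phi_0]=0$. Indeed, $\cG_0[\Phi_0](\vt)$ is the integral of $\vt''$ against a function, so that it suffices to consider $\vt=e^{-sx}-1+sx$ for $s>0$. The claim then reads $(U')^2/2+3U-2sU'=0$ for $U(s)=((1+2s)^{3/2}-1)/3-s$, which is easily checked.

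\begin{lemma}\label{L.2}
If $u\in\cU$ and $d:=\ve\ln\rho(u)\le1$, then
\begin{align}
&\langle\hat u,w-1\rangle+|q_2[u]-1|+|\alpha[u]-3|+|\beta[u]-2|\le Cd\,,\label{rates}\\
&\big|\cG[u](\vt)-\cG_0[u](\vt)\big|\le Cd\,M_5(u)\,,\qquad\vt\in\cT_4\,.\label{GG}
\end{align}
\end{lemma}

\begin{proof}
Note that $\ve\le2d$. By Jensen's inequality,
\begin{equation*}
\langle\hat u,w\rangle\le\big(1+M_{5/3}(u)\big)^{6\ve}\le e^{6d}\,,\qquad\ve\langle x\hat u,\ln_+x\rangle\le\frac\ve2\ln\big(1+M_5(u)\big)\le d\,.
\end{equation*}
Next,\begin{equation*}
|e^g-1|\le e^\ve w(x)w(y)-1+\ve\big(|\ln x|+|\ln y|\big)
\end{equation*}
by \eqref{kb}, while $\ve\ln_-x\le w(x)-1$ and $\ln_+x\le x$. Consequently,
\begin{equation*}
\iint(1+x)|e^g-1|\,\rd\hat u\,\rd\hat u\le Cd\,,\qquad\iint x^2|e^g-1|\,\rd\hat u\,\rd\hat u\le Cd\,M_5(u)\,.
\end{equation*}
These bounds and \eqref{tb} imply \eqref{rates} and \eqref{GG}.
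\end{proof}

Let $\eta\ge0$ be locally integrable on $[0,S)$. We call $u:[0,S)\to\cU$ an \emph{approximate solution with defect $\eta$} if $\rho(u)$ is locally bounded and
\begin{equation}\label{AS}
\Big|\langle u(\sigma_2)-u(\sigma_1),\vt\rangle-\int_{\sigma_1}^{\sigma_2}\cG[u](\vt)\,\rd\sigma\Big|\le\int_{\sigma_1}^{\sigma_2}\eta\,M_r(u)\,\rd\sigma
\end{equation}
for $\sigma_1<\sigma_2$, $r\in\{5/3,4,5\}$, and $\vt\in\cT_r$. In that case $u$ is vaguely continuous and $\rho(u)$ is continuous, so that $\cG[u](\vt)$ is continuous for each $\vt\in\cT$.

\begin{lemma}\label{L.3}
Let $\phi$ be a solution to \eqref{FD}. Write $M_2$, $\ell$, and $A$ for $M_2(\phi)$, $\ell(\phi)$, and $A(\phi)$, and set $\sigma(t):=\int_0^tA\,\rd s$. Then $u(\sigma(t)):=\mathcal{S}\phi(t)$ is an approximate solution with defect
\begin{equation}\label{eta}
\eta:=\frac CA\Big(\|a\|_\infty+\frac{\ell^{1/3}}{M_2}\,D\,M_{-1/3}(\phi)\Big)\,.
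\end{equation}
In addition,
\begin{equation}\label{mod}
\Big|\frac{\rd\ln M_2}{\rd\sigma}-q_2[u]\Big|+\Big|\frac{\rd\ln\ell}{\rd\sigma}-\beta[u]\Big|\le\eta\,.
\end{equation}
\end{lemma}

\begin{proof}
Set $L(\vt):=\ell^2(AM_2)^{-1}\langle\phi,\cL(\vt(\cdot/\ell))\rangle$. \Cref{L.1}, the homogeneity of $k$, and the chain rule give
\begin{align*}
\frac{\rd\ln M_2}{\rd\sigma}&=q_2[u]+L(x^2)\,,\qquad\frac{\rd\ln\ell}{\rd\sigma}=\beta[u]+L(x^3)-L(x^2)\,,\\
\frac{\rd}{\rd\sigma}\langle u,\vt\rangle&=Q[u](\vt)+L(\vt)-\frac{\rd\ln M_2}{\rd\sigma}\langle u,\vt\rangle-\frac{\rd\ln\ell}{\rd\sigma}\langle u,x\vt'-2\vt\rangle\,.
\end{align*}
For $r\in\{5/3,2,3,4,5\}$, we have $M_r(u)\ge1$ and
\begin{equation*}
M_{r-2}(u)\le M_{-1/3}(u)+M_3(u)\le2M_{-1/3}(u)=\frac{2\ell^{7/3}}{M_2}M_{-1/3}(\phi)\,.
\end{equation*}
It then follows from \eqref{tb} that, for $\vt\in\cT_r$,
\begin{equation*}
|L(\vt)|\le\frac{2\|a\|_\infty}{A}M_r(u)+\frac{D}{A\ell^2}M_{r-2}(u)\le\frac2A\Big(\|a\|_\infty+\frac{\ell^{1/3}}{M_2}\,D\,M_{-1/3}(\phi)\Big)M_r(u)\,,
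\end{equation*}
and both claims follow.
\end{proof}

%%%%%%%%%%%%%%%%
\section{Contraction}\label{S.3}
%%%%%%%%%%%%%%%%

\subsection{Two Distances}

For $u,v\in\cU$ and $r\in\{5/3,4\}$, we define
\begin{equation*}
H(z):=\frac16\big\langle u-v,(x-z)_+^3\big\rangle\,,\qquad N_r=N_r(u,v):=\int_0^\infty z^{r-4}|H(z)|\,\rd z\,.
\end{equation*}
The distance $N_4$ controls large sizes and $N_{5/3}$ controls small sizes. We introduce the non-negative functions
\begin{equation*}
\Theta_4(x,z):=\frac{(x-z)_+^3}{6}\,,\qquad\Theta_{5/3}(x,z):=\Theta_4(x,z)-\frac{x^3}{6}+\frac{zx^2}{2}\,,
\end{equation*}
which satisfy $\partial_x^2\Theta_4=(x-z)_+$ and $\partial_x^2\Theta_{5/3}=(z-x)_+$. Since $u$ and $v$ share their second and third moments, $H(z)=\langle u-v,\Theta_r(\cdot,z)\rangle$ for both values of $r$.

If $|\omega(z)|\le z^{r-4}$, then $\vt:=\int_0^\infty\omega(z)\Theta_r(\cdot,z)\,\rd z$ satisfies
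\begin{equation}\label{dual}
\vt^{(4)}=\omega\,,\qquad|\vt^{(i)}(x)|\le Cx^{r-i}\quad(0\le i\le3)\,,\qquad\langle u-v,\vt\rangle=\int_0^\infty\omega H\,\rd z\,,
\end{equation}
by Fubini's theorem. In particular, $N_r\le C(M_r(u)+M_r(v))$. We denote by $\vt_r$ the function obtained for $\omega=z^{r-4}\,\mathrm{sign}(H)$, so that $\langle u-v,\vt_r\rangle=N_r$.

\begin{lemma}\label{L.4}
Let $u,v\in\cU$. If $\psi\in W^4_{\infty,loc}((0,\infty))$ is such that $\psi^{(4)}/(x^{-7/3}+x)$ is bounded and $\psi(x)=o(x)$ as $x\to0$, then
\begin{equation}\label{ibp}
\langle u-v,\psi\rangle=\int_0^\infty\psi^{(4)}H\,\rd z\,.
\end{equation}
Moreover, $\langle u-v,x\vt_r'\rangle=rN_r$ for $r\in\{5/3,4\}$.
\end{lemma}

\begin{proof}
The function
\begin{equation*}
\psi-\int_0^1\psi^{(4)}(z)\Theta_{5/3}(\cdot,z)\,\rd z-\int_1^\infty\psi^{(4)}(z)\Theta_4(\cdot,z)\,\rd z
\end{equation*}
is a cubic polynomial which is $o(x)$ at zero, hence a combination of $x^2$ and $x^3$. The two integrals are respectively $O(x^{5/3})$ and $O(x^5)$, also with $|\psi^{(4)}|$ in place of $\psi^{(4)}$, and \eqref{ibp} follows from Fubini's theorem.

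Next, $0\le x\partial_x\Theta_r=3\Theta_r-z\partial_z\Theta_r$ by homogeneity, and $\int_0^\infty z^{r-4}x\partial_x\Theta_r\,\rd z=Cx^r$. Thus $z^{r-3}H'$ is integrable and
\begin{equation*}
\langle u-v,x\vt_r'\rangle=\int_0^\infty z^{r-4}\big(3|H|-z|H|'\big)\,\rd z=rN_r\,.
\end{equation*}
No boundary terms appear, because $z^{r-3}|H|$ has an integrable derivative and $z^{r-4}|H|$ is integrable.
\end{proof}

\begin{lemma}\label{L.5}
Let $u$ and $v$ be approximate solutions with defects $\eta_u$ and $\eta_v$, associated with possibly different kernels and corresponding operators $\cG$ and $\tilde\cG$. Then $N_r(u,v)$ is locally absolutely continuous and, almost everywhere,
\begin{equation*}
\frac{\rd N_r}{\rd\sigma}\le\cG[u](\vt_r)-\tilde\cG[v](\vt_r)+C\eta_uM_r(u)+C\eta_vM_r(v)\,.
\end{equation*}
\end{lemma}

\begin{proof}
The distance $N_r$ is the supremum of $\langle u-v,\vt\rangle$ over the functions $\vt$ in \eqref{dual}, which lie in a fixed multiple of $\cT_r$. Absolute continuity thus follows from \eqref{AS}. For $\sigma'<\sigma$ and $\vt_r$ taken at time $\sigma$,
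\begin{equation*}
N_r(\sigma)-N_r(\sigma')\le\langle u(\sigma)-u(\sigma'),\vt_r\rangle-\langle v(\sigma)-v(\sigma'),\vt_r\rangle\,.
\end{equation*}
We use \eqref{AS}, divide by $\sigma-\sigma'$, and let $\sigma'\to\sigma$ at a Lebesgue point of $\eta_u$ and $\eta_v$ where $N_r$ is differentiable.
\end{proof}

\subsection{The Main Estimate}

\begin{proposition}\label{P.C}
{\bf (a)} For all $u,v\in\cU$,
\begin{equation*}
\cG_0[u](\vt_4)-\cG_0[v](\vt_4)\le-N_4\,.
\end{equation*}

\noindent{\bf (b)} Given $R\ge2$, there are $\ve_R>0$, $K_R\ge1$, and $C_R>0$ with the following property. If $\ve\le\ve_R$ and $u,v\in\cU$ satisfy $\rho(u),\rho(v)\le R$, then $N:=N_{5/3}+K_RN_4$ and $\vt:=\vt_{5/3}+K_R\vt_4$ satisfy
\begin{align}
\cG[u](\vt)-\cG[v](\vt)&\le-\frac N4\,,\label{contr}\\
|q_2[u]-q_2[v]|+|q_3[u]-q_3[v]|&\le C_R\,\ve\,(N_{5/3}+N_4)\,.\label{qq}
\end{align}
\end{proposition}

\begin{proof}
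{\bf Step~1: The Leading Term.} Fix $r\in\{5/3,4\}$ and set
\begin{equation*}
\bar u:=\frac{u+v}{2}\,,\qquad\omega:=\vt_r^{(4)}\,,\qquad\psi_y(x):=k(x,y)\chi_{\vt_r}(x,y)\,.
\end{equation*}
By symmetry and \Cref{L.4},
\begin{equation}\label{dec}
\begin{split}
\cG[u](\vt_r)-\cG[v](\vt_r)&=\int\langle u-v,\psi_y\rangle\,\bar u(\rd y)+\big(\alpha[u]-r\beta[u]\big)N_r\\
&\quad+\big(\alpha[u]-\alpha[v]\big)\langle v,\vt_r\rangle-\big(\beta[u]-\beta[v]\big)\langle v,x\vt_r'\rangle\,.
\end{split}
\end{equation}
Leibniz' rule gives
\begin{equation*}
\psi_y^{(4)}(x)=k(x,y)\big[\omega(x+y)-\omega(x)\big]+P_r(x,y)\,,\qquad P_r:=\sum_{i=1}^4\binom4i\,\partial_x^ik\;\partial_x^{4-i}\chi_{\vt_r}\,.
\end{equation*}
Since $x^i\partial_x^i$ contains the factor $x\partial_x-1$ for $i\ge2$, we infer from \eqref{K} that
\begin{equation*}
|\partial_xk|\le(1+\ve)\frac kx\,,\qquad|\partial_x^ik|\le C\ve\frac{k}{x^i}\,,\quad2\le i\le4\,.
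\end{equation*}
Moreover, $\partial_x^j\chi_{\vt_r}=\vt_r^{(j)}(x+y)-\vt_r^{(j)}(x)$ for $j\ge1$, so that \eqref{tb} and \eqref{dual} yield
\begin{gather*}
|\partial_x^3\chi_{\vt_4}|\le y\,,\qquad|\partial_x^j\chi_{\vt_4}|\le Cx^{1-j}y(x+y)^2\,,\quad0\le j\le2\,,\\
|\partial_x^j\chi_{\vt_{5/3}}|\le Cx^{1-j}y(x+y)^{-1/3}\,,\quad0\le j\le3\,.
\end{gather*}
Therefore,
\begin{equation}\label{P}
\begin{split}
|P_4|&\le\Big[4+C\ve\Big(1+\frac yx\Big)^2\Big]y^2e^g\,,\\
|P_{5/3}|&\le Cx^{-7/3}\Big(\frac{x}{x+y}\Big)^{1/3}y^2e^g\,.
\end{split}
\end{equation}
In particular, \eqref{ibp} applies to $\psi_y$ for each fixed $y$. As $r\le4$,
\begin{equation*}
H(x)\big[\omega(x+y)-\omega(x)\big]\le|H(x)|\big[(x+y)^{r-4}-x^{r-4}\big]\le0\,.
\end{equation*}
The leading term can thus be discarded, whatever the size of $k$, and we obtain
\begin{equation}\label{key}
\int\langle u-v,\psi_y\rangle\,\bar u(\rd y)\le\int_0^\infty|H(x)|\int|P_r(x,y)|\,\bar u(\rd y)\,\rd x\,.
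\end{equation}
For $k=xy$, we have $|P_4|\le4y^2$, $\alpha\equiv3$, and $\beta\equiv2$. Then \eqref{dec} and \eqref{key} prove~(a), since $4+3-8=-1$.

\medskip
\noindent{\bf Step~2: The Remaining Terms.} We now let $\rho(u),\rho(v)\le R$ and $\ve\ln R\le1$, and write $C_R$ for constants depending only on $R$. \Cref{L.2} applies with $d\le C_R\ve$. We shall use that
\begin{equation*}
w(x)-1\le C\ve x^{-7/3}\,,\qquad w(x)\big(1+x^{-2}\big)\le C\big(1+x^{-7/3}\big)\,.
\end{equation*}

The differences $q_2[u]-q_2[v]$ and $q_3[u]-q_3[v]$ are obtained by integrating $2x^2y^2e^g$ and $3(x^3y^2+x^2y^3)e^g$ against $(u-v)(\rd x)\bar u(\rd y)$. The fourth derivatives in $x$ of these functions are bounded by $C\ve x^{-2}(1+x+y)y^2e^g$, because those of $x^2$ and $x^3$ vanish. Thus \eqref{qq} follows from \eqref{kb} and \eqref{ibp}. The last two terms in \eqref{dec} are then at most $C_R\ve(N_{5/3}+N_4)$.

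Next, by \eqref{kb}, \eqref{rates}, and \eqref{P},
\begin{equation*}
\int|P_4(x,y)|\,\bar u(\rd y)\le4+C_R\,\ve\big(1+x^{-7/3}\big)\,.
\end{equation*}
As for $P_{5/3}$, we bound $(x/(x+y))^{1/3}$ by $(x/y)^{1/6}$ if $x\le1$ and by one otherwise. Since $2\ve\le1/12$, we find a constant $K_R\ge1$ such that
\begin{equation*}
\int|P_{5/3}(x,y)|\,\bar u(\rd y)\le C_R\,x^{-7/3}\min\{x^{1/12},1\}\le\frac{x^{-7/3}}{24}+\frac{K_R}{2}\,.
\end{equation*}
Finally, $|\alpha[u]-r\beta[u]-3+2r|\le C_R\ve$ by \eqref{rates}. Collecting these estimates, we arrive at
\begin{align*}
\cG[u](\vt_4)-\cG[v](\vt_4)&\le-N_4+C_R\,\ve\,(N_{5/3}+N_4)\,,\\
\cG[u](\vt_{5/3})-\cG[v](\vt_{5/3})&\le-\frac{7}{24}N_{5/3}+\frac{K_R}{2}N_4+C_R\,\ve\,(N_{5/3}+N_4)\,.
\end{align*}
Adding $K_R$ times the first inequality to the second one gives \eqref{contr} when $\ve$ is small enough.
\end{proof}

%%%%%%%%%%%%%%%%
\section{An Absorbing Set}\label{S.4}
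%%%%%%%%%%%%%%%%

\Cref{P.C}~(b) requires $\ve$ to be small in terms of a bound on $\rho$. The next result shows that such a bound is eventually available with an absolute constant, even if $\rho$ is initially exponentially large in $1/\ve$.

\begin{proposition}\label{P.A}
There are absolute constants $\delta\in(0,1)$, $C_0\ge1$, and $R_0\ge\rho(\Phi_0)$ with the following property. Let $u$ be an approximate solution on $[0,S)$ with defect $\eta$ such that
\begin{equation}\label{boot}
\ve\ln\rho(u(\sigma))\le\delta\,,\quad\sigma\in[0,S)\,,\qquad\int_0^S\eta\,\rd\sigma\le\delta\,,
\end{equation}
and set $\rho_0:=\rho(u(0))$. Then $\rho(u(\sigma))\le\rho_0^{C_0}$ for $\sigma\in[0,S)$, and $\rho(u(\sigma))\le R_0$ for $\sigma\in[C_0\ln\rho_0,S)$.
\end{proposition}

\begin{proof}
We write $M_r$ for $M_r(u)$ and reduce $\delta$ finitely many times in the course of the proof.

\medskip
\noindent{\bf Step~1: Large Sizes.} By \eqref{kb}, \eqref{rates}, and the inequality $M_4^2\le M_5$,
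\begin{equation*}
Q[u](x^5)=\iint e^g\big(5x^3+10x^2y\big)\,\rd\hat u\,\rd\hat u\le(5+C\delta)M_5+CM_5^{1/2}\,,
\end{equation*}
while $\alpha[u]-5\beta[u]\le-7+C\delta$. Thus $\rd M_5/\rd\sigma\le(C\eta-1)M_5+C$, and
\begin{equation}\label{M5}
M_5(\sigma)\le C\big(1+\rho_0e^{-\sigma}\big)\,.
\end{equation}

\noindent{\bf Step~2: Comparison with $\Phi_0$.} We apply \Cref{L.5} to $u$ and to the stationary solution $\Phi_0$ associated with the kernel $xy$. Owing to \eqref{GG} and \Cref{P.C}~(a), the distance $N_4=N_4(u,\Phi_0)$ satisfies
\begin{equation*}
\frac{\rd N_4}{\rd\sigma}\le-N_4+C(\delta+\eta)M_5\,.
\end{equation*}
For $\sigma\ge\sigma_1:=\ln\rho_0$, both $M_5$ and $N_4$ are bounded by absolute constants according to \eqref{M5}. Hence
\begin{equation*}
N_4(\sigma)\le C\big(e^{\sigma_1-\sigma}+\delta\big)\,,\qquad\sigma\ge\sigma_1\,.
\end{equation*}
Given $z_0>0$, let $0\le\zeta\le1$ be a smooth function which equals one on $(0,z_0]$ and vanishes on $[2z_0,\infty)$. Choosing $\psi=x^2\zeta$ in \eqref{ibp} gives
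\begin{equation}\label{dust}
\hat u(\sigma)\big((0,z_0]\big)\le\hat\Phi_0\big((0,2z_0]\big)+C(z_0)\big(e^{\sigma_1-\sigma}+\delta\big)\,,\qquad\sigma\ge\sigma_1\,.
\end{equation}

\noindent{\bf Step~3: Small Sizes.} By \eqref{kb} and \eqref{tb},
\begin{equation*}
Q[u](x^{5/3})\le C\int x^{-1/3}\int_{(0,x]}w(y)\,\hat u(\rd y)\,\hat u(\rd x)\,.
\end{equation*}
We split the outer integral at $x=z_0$ and use \eqref{rates}, which also gives $\alpha[u]-\frac53\beta[u]\le-\frac13+C\delta$. This leads to
\begin{equation}\label{M53}
\frac{\rd M_{5/3}}{\rd\sigma}\le\Big[C_1\hat u\big((0,z_0]\big)-\frac13+C\delta+C\eta\Big]M_{5/3}+Cz_0^{-1/3}\,,
\end{equation}
with constants which do not depend on $z_0$. We fix $z_0$ such that $C_1\hat\Phi_0((0,2z_0])\le1/12$. By \eqref{dust}, if $\delta$ is small enough, there is an absolute constant $C_2$ such that the bracket in \eqref{M53} is at most $C\eta-1/6$ for $\sigma\ge\sigma_2:=\sigma_1+C_2$. For $\sigma\le\sigma_2$, it is at most $C(1+\eta)$. Gronwall's lemma gives
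\begin{equation*}
M_{5/3}(\sigma)\le C\rho_0^C\ \text{ for }\sigma\le\sigma_2\,,\qquad M_{5/3}(\sigma)\le C\big(1+\rho_0^Ce^{(\sigma_2-\sigma)/6}\big)\ \text{ for }\sigma\ge\sigma_2\,.
\end{equation*}
Recalling \eqref{M5} and $\rho_0\ge2$ completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%
\section{Self-Similar Gelation}\label{S.5}
%%%%%%%%%%%%%%%%

From now on, $N$ is the distance in \Cref{P.C}~(b) for $R=R_0$. \Cref{P.A} remains true with the same $C_0$ and $R_0$ if $\delta$ is decreased. We choose first $\delta$, then $c_*\le\delta$, and finally $\ve_*\le\min\{\ve_{R_0},c_*,c_*/\ln R_0\}$ small enough for the arguments below.

\subsection{Proof of Theorems~\ref{th1} and~\ref{th2}}

Let $\phi$ be as in \Cref{th2}. Such a solution exists by \Cref{P.E}, for instance when $D=0$, $a=0$, and $f$ is a Dirac mass. After measuring sizes in units of $\ell(f)$ and time in units of $1/A(f)$, we may assume that $f\in\cU$. Then \eqref{I} reads
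\begin{equation*}
M_1(f)M_5(f)\le e^{c_*/\ve}\,,\qquad\|a\|_\infty+DM_1(f)^3\le c_*\,.
\end{equation*}
Since $M_{5/3}(f)\le M_1(f)^{1/3}$, it follows that $\ve\ln\rho(f)\le2c_*$. We use the notation of \Cref{L.3} and set $S:=\sigma(T)\in(0,\infty]$. Constants which depend on the solution are denoted by $C_\phi$.

\bigskip
\noindent{\bf Step~1: Blow-up.} Let $S'\in(0,S]$ be maximal such that \eqref{boot} holds on $[0,S')$. On this interval, \eqref{rates} and \eqref{mod} give
\begin{equation}\label{growth}
|\ln M_2-\sigma|+|\ln\ell-2\sigma|\le C\delta(1+\sigma)\,.
\end{equation}
As $2-\lambda\le2\ve\le4\delta$, we deduce that $A\ge e^{\sigma/2}/2$ and $\ell^{1/3}/M_2\le2e^{-\sigma/4}$ if $\delta$ is small. Since $\rd t=\rd\sigma/A$, the corresponding times satisfy $t\le4$. It then follows from \eqref{neg} and \eqref{eta} that
\begin{equation}\label{etab}
\int_\sigma^{S'}\eta\,\rd\sigma'\le C\big(\|a\|_\infty+D^{1/3}M_1(f)\big)e^{-\sigma/4}\le Cc_*^{1/3}e^{-\sigma/4}\,.
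\end{equation}
Moreover, $\ve\ln\rho(u)\le2C_0c_*$ on $[0,S')$ by \Cref{P.A}. For $c_*$ small enough, both inequalities in \eqref{boot} thus hold with $\delta/2$ instead of $\delta$, so that $S'=S$ by continuity.

In particular, $T\le4$. As $\phi$ is maximal, $M_5(\phi)=M_2\ell^3M_5(u)$ is unbounded, and \eqref{growth} forces $S=\infty$. Finally, \Cref{P.A} provides $\sigma_0$ such that $\rho(u(\sigma))\le R_0$ for $\sigma\ge\sigma_0$.

\bigskip
\noindent{\bf Step~2: The Profile.} We apply \Cref{L.5} and \eqref{contr} to $u$ and its translate $u(\cdot+h)$, where $h>0$. For $\sigma\ge\sigma_0$, their distance satisfies
\begin{equation*}
\frac{\rd N}{\rd\sigma}\le-\frac N4+C\big(\eta(\sigma)+\eta(\sigma+h)\big)\,,\qquad N(\sigma_0)\le C\,.
\end{equation*}
By \eqref{etab}, $N(u(\sigma),u(\sigma+h))\le C_\phi e^{-\sigma/5}$ uniformly in $h$. In view of \eqref{ibp} and the bound on $\rho(u)$, the measures $u(\sigma)$ converge vaguely to some $\Phi\in\cU$ with $\rho(\Phi)\le R_0$. By Fatou's lemma,
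\begin{equation}\label{conv}
N(u(\sigma),\Phi)\le C_\phi e^{-\sigma/5}\,,\qquad\sigma\ge\sigma_0\,.
\end{equation}
For a test function $\vt$, we have $\cG[u(\sigma)](\vt)\to\cG[\Phi](\vt)$. Thus \eqref{AS} on $[\sigma,\sigma+1]$ shows that $\cG[\Phi](\vt)=0$. This identity extends to $\cT$, and $\Phi$ solves \eqref{PE} with $\beta$ and $\tau$ given by \eqref{PE2}. Setting $p:=\tau-1$, we infer from \eqref{rates} that
\begin{equation}\label{pb}
\beta=2+O(\ve)\,,\qquad p=\frac32+O(\ve)\,,\qquad q_2[\Phi]=(2-p)\beta\,.
\end{equation}

Let now $v\in\cU$ satisfy $\cG[v]=0$ and $\rho(v)\le e^{c_*/\ve}$. It is a constant approximate solution with zero defect, so that $\rho(v)\le R_0$ by \Cref{P.A}. Then \eqref{contr} gives $N(v,\Phi)=0$, that is, $v=\Phi$. This proves the existence and uniqueness stated in \Cref{th1}, and shows that $\Phi$ does not depend on $\phi$.

\bigskip
\noindent{\bf Step~3: The Exponent.} By \eqref{kb}, \eqref{tb}, and the explicit form of $\Phi_0$,
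\begin{equation*}
|\cG[\Phi_0](\vt)|=\big|\cG[\Phi_0](\vt)-\cG_0[\Phi_0](\vt)\big|\le C\ve\,,\qquad\vt\in\cT_{5/3}\cup\cT_4\,.
\end{equation*}
Hence $N(\Phi,\Phi_0)\le C\ve$ by \eqref{contr}, and $q_j[\Phi]=q_j[\Phi_0]+O(\ve^2)$ for $j=2,3$ by \eqref{qq}.

Let $X$ and $Y$ be independent random variables with law $\hat\Phi_0$, which is the gamma law of shape $1/2$ and mean one. Expanding $e^g$ and using the symmetry of $g$, we find
\begin{equation*}
\frac{q_3[\Phi]}{3q_2[\Phi]}=1+\mathbb{E}\big[(Z-1)\,g(X,Y)\big]+O(\ve^2)\,,\qquad Z:=\frac{X+Y}{2}\,.
\end{equation*}
The variable $Z$ is exponential with mean one and is independent of $(X/Z,Y/Z)$. By homogeneity, $g(X,Y)=(\lambda-2)\ln Z+g(X/Z,Y/Z)$. The last term does not contribute to the expectation, and $\mathbb{E}[(Z-1)\ln Z]=1$. Therefore $q_3[\Phi]/q_2[\Phi]=3+3(\lambda-2)+O(\ve^2)$ and
\begin{equation*}
p=2-\frac{1}{q_3[\Phi]/q_2[\Phi]-1}=\frac32+\frac34(\lambda-2)+O(\ve^2)\,,
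\end{equation*}
which is \eqref{tau}.

\bigskip
\noindent{\bf Step~4: The Scaling Laws.} We integrate \eqref{mod} with the help of \eqref{qq}, \eqref{etab}, \eqref{conv}, and \eqref{pb}. This gives $\ell_0>0$ and $m_*>0$ such that
\begin{equation}\label{laws}
\ell=\ell_0\,e^{\beta\sigma}\big(1+O(e^{-\sigma/5})\big)\,,\qquad M_2=m_*\,\ell^{2-p}\big(1+O(e^{-\sigma/5})\big)\,.
\end{equation}
Consequently, $A=m_*\ell^{\lambda-p}(1+O(e^{-\sigma/5}))$ and
\begin{equation*}
T-t=\int_\sigma^\infty\frac{\rd\sigma'}{A}=\frac{\ell^{p-\lambda}}{m_*(\lambda-p)\beta}\big(1+O(e^{-\sigma/5})\big)\,.
\end{equation*}
Since $(\lambda-p)\beta=1+O(\ve)$, we have $e^{-\sigma/5}=O((T-t)^{1/6})$, and \Cref{th2}~(a) follows.

The rate in \Cref{th2}~(b) is a consequence of \eqref{ibp} and \eqref{conv}. It implies in particular the convergence of $M_{5/3}(u)$ and $M_4(u)$. Together with the vague convergence of $u$, this gives the first statement in~(b).

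\bigskip
\noindent{\bf Step~5: The Power Laws.} For $s>0$, we set
\begin{equation*}
\psi_s(x):=e^{-sx}-1+sx\,,\qquad U(t,s):=\langle\phi(t),\psi_s\rangle\,,\qquad U_\Phi(s):=\langle\Phi,\psi_s\rangle\,.
\end{equation*}
Then $\chi_{\psi_s}=(1-e^{-sx})(1-e^{-sy})$. We use \eqref{kb} for $k(x,y)=s^{-\lambda}k(sx,sy)$ and the inequality $zw(z)\min\{1,z\}\le z^{5/3}$ to obtain
\begin{equation*}
|\partial_tU|\le Cs^{10/3-\lambda}M_{5/3}(\phi)^2+2\|a\|_\infty s^{5/3}M_{5/3}(\phi)+Ds^2M_0(\phi)\,.
\end{equation*}
By \eqref{laws}, $M_{5/3}(\phi)\le C_\phi\ell^{5/3-p}$. Setting $\gamma:=p+\lambda-10/3=1/6+O(\ve)>0$, we infer from \eqref{neg} and \eqref{laws} that
\begin{equation}\label{frozen}
\int_t^T|\partial_tU(t',s)|\,\rd t'\le C_\phi\,s^p\big(s\ell(t)\big)^{-\gamma}+C_\phi\,s^{5/3}\,,\qquad s\in(0,1]\,,\ t\in[0,T)\,.
\end{equation}
The same computation shows that the time derivative of $\langle\phi,\vt\rangle$ is integrable on $(0,T)$ for every $\vt\in C_c^2((0,\infty))$. Hence the vague limit $\phi(T)$ exists. By \eqref{frozen} with $t=0$, $U(t,s)/s\to0$ as $s\to0$, uniformly in $t$. Thus no mass escapes to infinity, and $U(t,s)\to U(T,s):=\langle\phi(T),\psi_s\rangle$ as $t\to T$.

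Fix $z>0$. For small $s$, we choose $t$ such that $s\ell(t)=z$. As $s\to0$, we have $t\to T$ and $s^{-p}U(t,s)\to m_*z^{-p}U_\Phi(z)$ by Step~4. Since $p<5/3$, \eqref{frozen} gives
\begin{equation*}
\limsup_{s\to0}\big|s^{-p}U(T,s)-m_*z^{-p}U_\Phi(z)\big|\le C_\phi z^{-\gamma}\,.
\end{equation*}
Letting $z\to\infty$, we conclude that the limits
\begin{equation*}
\kappa_0:=\lim_{z\to\infty}z^{-p}U_\Phi(z)\,,\qquad\lim_{s\to0}s^{-p}U(T,s)=m_*\kappa_0
\end{equation*}
exist and are finite. Moreover, $\kappa_0>0$, because $\beta(zU_\Phi'-pU_\Phi)=Q[\Phi](\psi_z)>0$.

The first two derivatives of $U_\Phi$ and $U(T,\cdot)$ are monotone, so that these asymptotic relations can be differentiated twice by the monotone density theorem. The second derivatives are the Laplace transforms of $x^2\Phi$ and $x^2\phi(T)$. Karamata's Tauberian theorem \cite[Section~1.7]{BGT} then yields \eqref{small} and \eqref{large} with $\kappa=\kappa_0p(p-1)/\Gamma(3-p)$.

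\bigskip
\noindent{\bf Step~6: Positivity and Decay of $\Phi$.} Choosing $\vt(x)=x\int_0^x\zeta$ with $\zeta\in C_c^\infty((0,\infty))$ in \eqref{PE} shows that $\Phi$ has a density, given by
\begin{equation*}
z^2\Phi(z)=(p-1)\int_z^\infty x\,\Phi(\rd x)+\frac1\beta\iint_{\{x<z<x+y\}}x\,k(x,y)\,\Phi(\rd x)\Phi(\rd y)\,.
\end{equation*}
If the support of $\Phi$ had a maximum $x_0$, the last term would be positive on $(x_0,3x_0/2)$, a contradiction. Hence the first term is positive everywhere, and so is $\Phi$.

We now write $M_n$ for $M_n(\Phi)$. Let $n\ge6$ be an integer with $M_{n-1}<\infty$. For $L>1$, we define $\vt\in\cT$ by $\vt''=x^2\min\{x,L\}^{n-4}$. Then $x\vt'\ge4\vt$ and, by \eqref{chi},
\begin{equation*}
\chi_\vt(x,y)\le y\vt'(x)+C(n)x^{n-2}y^2\,,\qquad y\le x\,.
\end{equation*}
It follows from \eqref{PE}, \eqref{kb}, and \eqref{rates} that
\begin{equation*}
\beta\Big(1-\frac p4\Big)\langle\Phi,x\vt'\rangle\le(1+C\ve)\langle\Phi,x\vt'\rangle+C(n)\big(1+M_{n-1}\big)\,.
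\end{equation*}
Since $\beta(1-p/4)=5/4+O(\ve)$, letting $L\to\infty$ gives $M_n<\infty$. By induction, all moments of order at least two are finite, and \eqref{PE} holds for $\vt=x^n$.

As $\langle\Phi,wx^j\rangle\le(1+C\ve)M_j$ for integers $j\ge2$, we obtain, for $n\ge4$,
\begin{equation*}
\beta(n-p)M_n\le(1+C\ve)\bigg[nM_n+\frac12\sum_{j=2}^{n-2}\binom njM_{j+1}M_{n-j+1}\bigg]\,.
\end{equation*}
By \eqref{pb}, $\beta(n-p)-(1+C\ve)n\ge n/5$. The numbers $r_i:=M_{i+2}/(i+1)!$ therefore satisfy $r_i\le3\sum_{j=1}^{i-1}r_jr_{i-j}$ for $i\ge2$. Comparison with the Catalan numbers gives $r_i\le C^i$, which is the exponential integrability claimed in \Cref{th1}~(a). The proof of both theorems is complete. \qed

\subsection{Proof of \Cref{cor}}

In this proof, the positive constants $c$ and $C$ may depend on $\phi$. We set
\begin{equation*}
G(t):=M_1(\phi(T))-M_1(\phi(t))\,.
\end{equation*}
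Choosing $\vt=\min\{x,R\}$ and letting $R\to\infty$ shows that $G$ is non-negative and non-decreasing. If $\vt\ge0$ is convex with $\vt(0)=0$ and $\vt-\vt'(\infty)x$ is bounded, then
\begin{equation}\label{Y}
Y(t):=\langle\phi(t),\vt\rangle+\vt'(\infty)G(t)\quad\text{satisfies}\quad Y'=Q[\phi](\vt)\ge0\,.
\end{equation}

\medskip
\noindent{\bf Step~1: Upper Bound.} Define $\psi\in\cT$ by $\psi''=\min\{x^{-2\ve},x^{-3}\}$. It is comparable to $xw(x)\min\{1,x\}$. As $\psi'$ is concave, we have, for $y\le x$,
\begin{equation*}
\chi_\psi(x,y)\le\min\Big\{y\psi'(x),\int_0^\infty z\psi''(z)\,\rd z\Big\}\le C\min\{1,y\}\frac{\psi(x)}{x}\,,
\end{equation*}
so that $k\chi_\psi\le C\psi(x)\psi(y)$ by \eqref{kb}. For $\vt=\psi(s\,\cdot)$ with $s\in(0,1]$, \eqref{Y} thus gives $Y'\le Cs^{-\lambda}Y^2$. Since $1<p<2-2\ve$, \eqref{large} and a dyadic decomposition yield $Y(T)\le Cs^p$. Hence $sG(t)\le CY(t)\le Cs^p$ for $t-T\le cs^{\lambda-p}$, which is the upper bound.

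\medskip
\noindent{\bf Step~2: Lower Bound.} We adapt the argument of \cite{EMP}. Let $Y_R$ be given by \eqref{Y} with $\vt=(x-R)_+$. It is non-decreasing in $t$, non-increasing in $R$, and bounded by $M_1(\phi(T))$. By \eqref{large}, $Y_R(T)\ge cR^{1-p}$ for large $R$. Since $\chi_\vt=R$ on $[R,\infty)^2$,
\begin{equation*}
Y_R'\ge cR^{\lambda-1}\Big(\int_{[R,2R)}x\,\phi(t,\rd x)\Big)^2\,.
\end{equation*}
We integrate this inequality with $2^jR$ in place of $R$, take square roots, and sum over $j\ge0$. Setting $m_R(t):=\int_{[R,\infty)}x\,\phi(t,\rd x)$ and using $\lambda>1$, we find
\begin{equation*}
\int_T^tm_R^2\,\rd t'\le CR^{1-\lambda}\,Y_R(t)\,.
\end{equation*}

As long as $G\le Y_R(T)/2$, we have $m_R\ge Y_R-G\ge Y_R/2$. The bounded function $Z(t):=\int_T^tY_R^2\,\rd t'$ then satisfies
\begin{equation*}
Z'\ge cR^{2(\lambda-1)}Z^2\,,\qquad Z(T+h)\ge hY_R(T)^2\,.
\end{equation*}
With $h:=R^{1-\lambda}/Y_R(T)\le CR^{p-\lambda}$, these inequalities cannot persist beyond the time $T+Ch$. Consequently, $G(T+CR^{p-\lambda})\ge cR^{1-p}$ for large $R$, which is the lower bound. \qed

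%%%%%%%%%%%%%%%%
\end{document}
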